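\documentclass[a4paper,fleqn]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathpazo}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The resilience threshold of online coin flipping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\hrulefill
\begin{abstract}
  \noindent
  In online coin flipping, $n$ players speak once each in a fixed order, and the outcome is a function of the word they
  produce. Honest players say uniformly random letters from an alphabet of size $q$, while the members of a coalition,
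  chosen in advance, may react to everything said so far. The coin is resilient if both outcomes keep a probability
  bounded away from zero. For one-bit messages, the best published construction withstands $\Omega(n/\log n)$ cheaters,
  and a classical theorem of Saks rules out $n/2$.

  We prove that the critical fraction of cheaters is exactly $(q-1)/(2q-1)$. In particular, it is $1/3$ for one-bit
  messages. The same threshold holds for dice with any fixed number of faces and for leader election. Below the
  threshold our protocols run in polynomial time, and above it every protocol can be defeated with probability
  exponentially close to one.

  \vspace{1em}
  \noindent{\footnotesize\emph{Keywords}: collective coin flipping, leader election, online adversary, symbol-fixing
  source, winning set, sampler}
\end{abstract}
\hrulefill

\section{Introduction}
Suppose that $n$ players write a word $x_0 \dotsm x_{n-1}$ over an alphabet $A$ of size $q$ from left to right, player
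$i$ contributing the letter $x_i$. A function $f\colon A^n \to \{0,1\}$, known to everybody, turns the word into the
result of a coin toss. The \emph{good} players pick their letters uniformly at random. The \emph{bad} players form a
\emph{coalition}, which is chosen with knowledge of $f$ but before the first letter is written. They see the prefix
written so far, and they try to decide the result.

For example, let $A = \{0,1\}$ and $n = 3$, and let $f$ output $x_1$ if $x_0 = 0$ and $x_2$ if $x_0 = 1$. Player $0$
alone has no power, since both of her options lead to a fair bit that she has not yet seen. Either of the other players
can obtain a preferred result with probability $3/4$, and any two players together can obtain it with certainty. For
growing $n$, a coin is called \emph{$\beta$-resilient} if both results have probability at least a positive constant
against all coalitions of at most $\beta n$ players. The basic problem is to find for which $\beta$ this can be achieved.

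Collective coin flipping was introduced by Ben-Or and Linial \cite{BL}, and the problem has been settled in two
neighboring models. If the players speak once and the coalition may wait for all good letters, then no $\beta > 0$ is
possible. For bits this is the theorem of Kahn, Kalai, and Linial \cite{KKL}, and Chattopadhyay and Gurumukhani
\cite{CG} recently extended it to arbitrary alphabets. If interaction is unrestricted, then the threshold is $1/2$.
Saks \cite{Saks} proved the upper bound, Alon and Naor \cite{AN} showed that the threshold is positive, and Boppana and
Narayanan \cite{BN} reached every $\beta < 1/2$. Faster protocols were given by Russell and Zuckerman \cite{RZ} and by
Feige \cite{Feige}. In these protocols, players speak repeatedly or in an order that depends on earlier messages.

The words produced in our model are known as uniform \emph{online non-oblivious symbol-fixing sources}. They were
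introduced, under a different name, by Aggarwal et al.\ \cite{AORSV} and studied further in \cite{CGR,CGRS}. The work
closest to ours is that of Chattopadhyay, Gurumukhani, Ringach, and Servedio \cite{CGRS}, who ask for the exact
trade-off between the number of bad players and the bias of the coin. They construct coins with bias at most $1/100$
against $\Omega(n/\log n)$ bad players when $q = 2$, and against $\Omega(n/\log^* n)$ bad players when the messages have
$\log n$ bits. The impossibility results of \cite{AORSV,CGRS} show that a small constant fraction of bad players causes
a small constant bias, which does not exclude resilience. Thus these results, together with Saks's bound, only place
the threshold in the interval $[0,1/2]$.

In this paper, we determine the threshold for every alphabet. Our main result, Theorem~\ref{thm:main}, says that it
equals
\begin{equation*}
  \beta_q = \frac{q-1}{2q-1}.
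\end{equation*}
For $\beta < \beta_q$, there is a $\beta$-resilient coin computable in polynomial time. For $\beta > \beta_q$, every
coin has a coalition of at most $\beta n$ players that obtains one of the results with probability $1 - e^{-\Omega(n)}$.
The same threshold applies to dice with any fixed number of faces and to the election of a good leader. In terms of the
trade-off of \cite{CGRS}, we locate the point where the optimal bias reaches the trivial value $1/2$. We make no attempt
to optimize the bias below this point, and the success probabilities we obtain are very small constants. A consequence
is that an honest majority does not suffice for any fixed alphabet, whereas messages of
$\log_2(1/\varepsilon) + \mathcal{O}(1)$ bits are necessary and sufficient for resilience $1/2 - \varepsilon$.

The value $\beta_q$ comes from counting the turn orders for which a player wins a word-building game. The number of
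these equals the number of target words \cite{ARS,ST}. It follows that a fraction $\theta + o(1)$ of the players, where
$\theta = 1 - 1/q$, can force any event that is not exponentially unlikely. Hence a prefix of length $t$ can be bought
for about $\theta t$ players and the remaining suffix for $n - t$ players. The two prices agree when both are
$\beta_q n$. We also prove that the fraction $\theta$ is optimal, even for events of constant probability; see
Theorem~\ref{thm:one_sided}.

Most of the paper is devoted to showing that there is no cheaper attack. We cut the word into a bounded number of
blocks. A block in which the density of bad players is somewhat less than $\theta$ produces committees of many sizes,
some of which are bound to contain good players. With their help, every later block of bad density $b$ produces a sample
of bounded size of which only a proportion close to $b$ is spoiled. These samples appoint a bounded number of voters.
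The condition $\beta < \beta_q$ is exactly what makes any two possible sets of good voters intersect. Reducing
committees with samplers goes back to \cite{Zuckerman,RZ}, and using an online source to sample positions of the same
source appears in \cite{CGRS}. The other borrowed techniques are credited where they are used.

\section{Preliminaries}
We write $[n] = \{0, \ldots, n-1\}$ and identify the players with the elements of $[n]$. Intervals are intervals of
integers. Throughout, $q \geq 2$ is fixed, $A = [q]$, and
\begin{equation*}
  \theta = 1 - \frac{1}{q}, \qquad \text{so that} \qquad \beta_q = \frac{\theta}{1+\theta}.
\end{equation*}
The \emph{density} of a set $B$ in a finite set $I$ is $|B \cap I|/|I|$.

Let $B \subseteq [n]$. A \emph{$B$-source} is a random word $x = x_0 \dotsm x_{n-1}$ in $A^n$ such that, for each
$i \notin B$, the letter $x_i$ is uniform conditionally on $x_0 \dotsm x_{i-1}$. A \emph{history} is a prefix of
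positive probability. By the chain rule, conditionally on any history, the letters of the good players who have not yet
spoken are independent and uniform. This is the only property of sources that our protocols use.

\begin{definition}
  Let $r \geq 2$. A \emph{die with $r$ faces} is a sequence of maps $f_n\colon A^n \to [r]$ defined for all large $n$.
  It is \emph{$\beta$-resilient} if there exists $\rho > 0$ such that $\Pr[f_n(x) = \mu] \geq \rho$ for all large $n$,
  all $B \subseteq [n]$ with $|B| \leq \beta n$, all $B$-sources $x$, and all $\mu \in [r]$. A \emph{coin} is a die with
  two faces.

  An \emph{election} is a sequence of maps $f_n\colon A^n \to [n]$ defined for all large $n$. It is
  \emph{$\beta$-resilient} if there exists $\rho > 0$ such that $\Pr[f_n(x) \notin B] \geq \rho$ for all such $n$, $B$,
  and $x$.
\end{definition}

\section{Winning Sets and Large Coalitions}
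In this section, we show that resilience is impossible above $\beta_q$. We use the winning sets of Salo and Törmä
\cite{ST} in the formulation of Peltomäki and Salo \cite{PS}.

Let $X \subseteq A^t$ and $\alpha \in A^t$. Alice and Bob build a word of length $t$ from left to right. For position
$j$, Alice offers $\alpha_j + 1$ distinct letters and Bob takes one of them. The \emph{winning set} $W(X)$ consists of
those $\alpha$ for which Alice can ensure that the resulting word lies in $X$. The following identity is known
\cite{ST}. For $q = 2$, it is the order-shattering theorem of Anstee, Rónyai, and Sali \cite{ARS}. We include the short
proof.

\begin{lemma}\label{lem:count}
  We have $|W(X)| = |X|$ for all $X \subseteq A^t$.
\end{lemma}
\begin{proof}
  The case $t = 0$ is trivial. Let $t > 0$, set $X_a = \{u : au \in X\}$, and let $k(\alpha)$ be the number of letters
  $a$ with $\alpha \in W(X_a)$. For $j \in A$, we have $j\alpha \in W(X)$ if and only if $j + 1 \leq k(\alpha)$. By
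  induction, $|W(X)| = \sum_\alpha k(\alpha) = \sum_a |W(X_a)| = \sum_a |X_a| = |X|$.
\end{proof}

A coalition \emph{forces} $X$ if it can make the word land in $X$ whatever the other players write.

\begin{lemma}\label{lem:force}
  Let $\varepsilon > 0$. If $X$ has density greater than $e^{-2\varepsilon^2 t}$ in $A^t$, then some coalition of at
  most $(\theta + \varepsilon)t$ players forces $X$.
\end{lemma}
\begin{proof}
  Put $B_\alpha = \{j : \alpha_j < q-1\}$. By Hoeffding's inequality, the words $\alpha$ with
  $|B_\alpha| > (\theta + \varepsilon)t$ have density at most $e^{-2\varepsilon^2 t}$. Lemma~\ref{lem:count} therefore
  gives $\alpha \in W(X)$ with $|B_\alpha| \leq (\theta + \varepsilon)t$. The players of $B_\alpha$ follow Alice's
  winning strategy and write any letter that she offers. At all other positions she offers the whole alphabet.
\end{proof}

\begin{proposition}\label{prp:attack}
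  Let $\beta > \beta_q$. There exists $c > 0$ such that the following hold for all large $n$.
  \begin{enumerate}[(i)]
    \item For every $r \geq 2$ and $f\colon A^n \to [r]$, there are a coalition $B$ with $|B| \leq \beta n$, a
          $B$-source $x$, and a face $\mu$ such that $\Pr[f(x) = \mu] \leq e^{-cn}$.
    \item For every $f\colon A^n \to [n]$, there are a coalition $B$ with $|B| \leq \beta n$ and a $B$-source $x$ such
          that $\Pr[f(x) \notin B] \leq e^{-cn}$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $\varepsilon = (\beta - \beta_q)/3$ and $t = \lceil n/(1+\theta) \rceil$. Then $n - t \leq \beta_q n$, and
  $(\theta + \varepsilon)t \leq (\beta - \varepsilon)n$ for large $n$. For $u \in A^t$, let
  $Z(u) = \{f(uv) : v \in A^{n-t}\}$.

  (i) If the set $\{u : 0 \notin Z(u)\}$ has density greater than $e^{-2\varepsilon^2 t}$, then the coalition of
  Lemma~\ref{lem:force} forces it, and the face $0$ never occurs. Otherwise the last $n - t$ players obtain the face $0$
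  except with probability $e^{-2\varepsilon^2 t}$, and we take $\mu = 1$.

  (ii) Choose $\zeta \in (0, \varepsilon)$ so small that $[n]$ has at most $e^{\varepsilon^2 t}$ subsets of size at most
  $\zeta n$ for all large $n$. Suppose first that the words $u$ with $|Z(u)| \leq \zeta n$ have density greater than
  $e^{-\varepsilon^2 t}$. Then there is a set $Z$ with $|Z| \leq \zeta n$ such that $\{u : Z(u) = Z\}$ has density
  greater than $e^{-2\varepsilon^2 t}$. We force this set by Lemma~\ref{lem:force} and add $Z$ to the coalition. The
  leader is then always bad.

  In the remaining case, draw $\lfloor \zeta n \rfloor$ players independently and uniformly. They miss a given set of
  size greater than $\zeta n$ with probability at most $(1-\zeta)^{\lfloor \zeta n \rfloor}$. Hence there is a set $Y$
  with $|Y| \leq \zeta n$ such that the words $u$ with $Y \cap Z(u) = \emptyset$ have density at most
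  $e^{-\varepsilon^2 t} + (1-\zeta)^{\lfloor \zeta n \rfloor}$. The coalition $Y \cup [t, n)$ behaves honestly on the
  first $t$ positions and then elects a member of $Y$ whenever possible.
\end{proof}

\section{Samples and Seeds}\label{sec:samples}
In this section, we describe how a tree of intervals reduces a large set of addresses to a small sample. The tree will
be used twice, with two different ways of generating seeds.

\subsection{Nodes and Windows}
Let $\gamma \leq 1/32$ be a power of $1/2$. We set
\begin{equation*}
  h = \frac{1}{\gamma}, \quad K = \frac{4}{\gamma}, \quad m = \left\lceil \frac{24 \log_2 q}{\gamma} \right\rceil, \quad
  R = 2^{m(m+1)}, \quad Q = KR, \quad N_d = R^d.
\end{equation*}
Notice that $K \leq R^{1/8}$ and that $Q$ is a power of $2$. Our error terms are
\begin{equation*}
  \Delta_d = 5 \cdot 2^{-d/3}, \qquad \eta_d = 2^{-d/4}, \qquad \delta_d = \exp(-N_d^{1/9}).
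\end{equation*}
Let $d_0$ be a large constant depending only on $q$ and $\gamma$. Finitely many of the estimates below hold for all
large $d$, uniformly in $n$, and we choose $d_0$ so that they hold for $d \geq d_0$. Among them are
\begin{equation}\label{eq:errors}
  \Delta_{d+1} + 2^{-d/3} \leq \Delta_d \quad \text{and} \quad 2K\delta_{d+1} + 2^d \exp(-N_d^{1/8}) \leq \delta_d.
\end{equation}
The number $n$ is always large compared to all constants.

Let $D$ be the least integer with $N_D \geq n^2$. Then $N_D = \mathcal{O}(n^2)$ and $K^D = \mathcal{O}(n^{1/4})$. Let
$\ell$ be the largest multiple of $K^D$ with $h\ell \leq n$. The \emph{blocks} are the intervals
$I_i = [(i-1)\ell, i\ell)$ for $1 \leq i \leq h$. The letters of the remaining $\mathcal{O}(n^{1/4})$ players are
ignored. Put $\ell_d = \ell/K^d$, so that $\ell_d = \Omega(n^{3/4})$ for $d \leq D$.

\begin{definition}
  Let $d_0 \leq d \leq D$. For an interval $v = [a, a + \ell_d)$, where $a$ is a multiple of $\ell_d$, define its
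  \emph{window} by
  \begin{equation*}
    J_v = [a + 2\ell_d, a + K\ell_d).
  \end{equation*}
  We call $v$ a \emph{node of depth $d$} if $v$ and $J_v$ lie in the same block. If $d < D$, then the \emph{children}
  of $v$ are the $K$ intervals of length $\ell_{d+1}$ that partition $v$.
\end{definition}

Since $K\ell_{d+1} = \ell_d$, the window of a child of $v$ ends before $J_v$ begins. In particular, the children of a
node are nodes. The windows of unrelated nodes may overlap.

Fix a coalition $B$, and let $b_i$ be its density in $I_i$. For $0 < \tau \leq 1$, call a node $v$
\emph{$\tau$-safe} if $B$ has density at most $\tau + \gamma$ in $J_v$. Set $\pi_\tau(v) = 1$ if $v$ has depth $D$. At
smaller depths, let $\pi_\tau(v)$ be the average of $\pi_\tau$ over the children of $v$ if $v$ is $\tau$-safe, and let
$\pi_\tau(v) = 0$ otherwise. Thus $\pi_\tau(v)$ is the proportion of descending paths from $v$ that meet no unsafe node
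of depth less than $D$. Although the number of levels is unbounded, they all together cost only one application of
Riesz's rising sun argument.

\begin{lemma}\label{lem:sun}
  For $d_0 \leq d \leq D$, the average of $\pi_\tau$ over the nodes of depth $d$ in $I_i$ is at least
  $1 - b_i/\tau - \gamma/2$.
\end{lemma}
\begin{proof}
  Let $Y$ be the set of first elements of those subintervals of $I_i$ in which $B$ has density greater than $\tau$.
  Proceeding greedily from left to right, we cover $Y$ by disjoint such intervals. Hence $|Y| \leq b_i \ell/\tau$.

  Suppose that a node $v$ contains an element $y \notin Y$. The interval from $y$ to the end of $J_v$ has length at most
  $K|v|$, so the density of $B$ in $J_v$ is at most $\tau K/(K-2) \leq \tau + \gamma$. Thus $v$ is $\tau$-safe. By
  downward induction on the depth, $\pi_\tau(v) \geq |v \setminus Y|/|v|$ for every node $v$ in $I_i$. The nodes of
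  depth $d$ cover all but $(K-1)\ell_d \leq \gamma\ell/2$ elements of $I_i$, which gives the bound.
\end{proof}

\subsection{Addresses and Samples}
The elements of $\Omega = [N_D]$ are called \emph{addresses}. For $G \subseteq \Omega$, let $\lambda(G)$ be the density
of $G$ in $\Omega$. If $P$ is a list of addresses, then $\lambda_P(G)$ is the proportion of its entries that lie in $G$.
Cut $\Omega$ into $N_d$ intervals of equal length, the \emph{strata} of depth $d$. A \emph{sample of depth $d$} is a
list with one address from each of these strata. The only sample of depth $D$ is $\Omega$ itself.

The same addresses serve to select from many sets. If $Y = \{y_0, \ldots, y_{T-1}\}$ is an ordered set with
$1 \leq T \leq N_D$, we say that the address $\omega$ \emph{names} the element $y_{\lfloor \omega T/N_D \rfloor}$. Each
element is named by an interval of at least $N_D/(2T)$ and at most $2N_D/T$ addresses. Such an interval meets at most
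$2N_d/T + 2$ strata of depth $d$. This proves the following.

\begin{lemma}\label{lem:names}
  If a subset of $Y$ has density $g$, then the set $G$ of addresses naming its elements satisfies
  $g/2 \leq \lambda(G) \leq 2g$. If a list has equally many entries in all strata of depth $d$, then each element of $Y$
  is named by a proportion at most $2/T + 2/N_d$ of its entries.
\end{lemma}

We pass from larger samples to smaller ones with an error-correcting code. The next lemma is standard. The code is a
Reed--Muller code concatenated with a Hadamard code, and the estimate is the Johnson bound.

\begin{lemma}\label{lem:code}
  Let $d \geq d_0$. There is a map $\sigma \mapsto c^\sigma$ from binary words of length $4^{-md}N_d$ to $[Q]^{N_d}$,
  computable in time polynomial in $N_d$, such that for every $E \subseteq [N_d] \times [Q]$ fewer than $2^d$ words
  $\sigma$ satisfy
  \begin{equation}\label{eq:bad_seed}
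    \frac{|\{a \in [N_d] : (a, c^\sigma_a) \in E\}|}{N_d} - \frac{|E|}{QN_d} < -2^{-d/3}.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $\mathbb{F}$ be the field with $2^{md}$ elements, and identify $[N_d]$ with $\mathbb{F}^m \times \mathbb{F}$.
  View $[Q]$ as a vector space over $\mathbb{F}_2$, and fix an $\mathbb{F}_2$-linear surjection
  $\varphi\colon \mathbb{F} \to [Q]$. There are $2^{m(m-1)d} = 4^{-md}N_d$ monomials in $m$ variables with all exponents
  less than $2^{(m-1)d}$. Let $p_\sigma$ be the polynomial whose coefficients at these monomials are the bits of
  $\sigma$, and set $c^\sigma_{(z,w)} = \varphi(w p_\sigma(z))$. By the Schwartz--Zippel lemma, two distinct such
  polynomials agree on a proportion at most $m2^{-d}$ of the points $z$. At any other $z$, the codewords agree for
  exactly a proportion $1/Q$ of the values $w$. So distinct codewords agree in a proportion at most $1/Q + m2^{-d}$ of
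  the positions.

  Equip the real functions on $[N_d] \times [Q]$ with the usual inner product divided by $N_d$, and put
  $e^\sigma(a,k) = \mathbf{1}[c^\sigma_a = k] - 1/Q$. Then $\|e^\sigma\| \leq 1$, and
  $\langle e^\sigma, e^{\sigma'} \rangle \leq m2^{-d}$ for $\sigma \neq \sigma'$. The left side of \eqref{eq:bad_seed}
  is $\langle e^\sigma, \mathbf{1}_E \rangle$, and $\|\mathbf{1}_E\|^2 \leq Q$. If $2^d$ words satisfy
  \eqref{eq:bad_seed}, then the average $e$ of their vectors has $\|e\|^2 \leq (m+1)2^{-d}$. Thus
  $2^{-d/3} < |\langle e, \mathbf{1}_E \rangle| \leq \sqrt{Q(m+1)} \cdot 2^{-d/2}$, which is false for $d \geq d_0$.
\end{proof}

We attach samples to nodes by downward recursion on the depth. A node of depth $D$ receives the sample $\Omega$. Let $v$
have depth $d < D$. The concatenation of the samples of its children is the \emph{pool} of $v$. It has exactly $Q$
entries in each stratum of depth $d$, so we index its entries by $[N_d] \times [Q]$. From the letters written up to the
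end of $J_v$, the node computes a \emph{seed} $\sigma$, a binary word of length $4^{-md}N_d$. The sample of $v$ consists
of the pool entries $(a, c^\sigma_a)$ for $a \in [N_d]$. It remains to specify the seeds. However this is done, the pool
of $v$ is determined before $J_v$ begins, and its sample is determined when $J_v$ ends.

Given a history ending just before $J_v$, we say that the seed of $v$ is \emph{spread} if none of its values has
conditional probability greater than $\exp(-N_d^{1/8})$. Since the history fixes the pool, Lemma~\ref{lem:code} gives
the following.

\begin{lemma}\label{lem:step}
  Let $v$ be a node of depth $d < D$ with pool $S$ and sample $P$, and let $G \subseteq \Omega$. Conditionally on a
  history for which the seed of $v$ is spread, we have $\lambda_P(G) \geq \lambda_S(G) - 2^{-d/3}$ except with
  probability at most $2^d \exp(-N_d^{1/8})$.
\end{lemma}

\section{Samples from a Sparse Block}
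In this section, we construct seeds that need no outside help and tolerate a density of bad players close to $\theta$.
We apply Feige's lightest bin method \cite{Feige} to small groups of players. The groups must be numerous enough that
some of them are entirely good, but far fewer than the words that a group can write. The next lemma, a greedy
construction of a Turán system, shows that both demands can be met. Put
\begin{equation*}
  s_d = 3md/\gamma \quad \text{and} \quad L_d = 2s_d/\gamma.
\end{equation*}
By the choice of $m$, we have $q^{s_d} \leq N_d^{1/8}$.

\begin{lemma}\label{lem:turan}
  There is a family $H_d$ of at most $2L_d 8^{-md} q^{s_d}$ subsets of $[L_d]$, each of size $s_d$, such that every set
  of density at least $1/q + \gamma$ in $[L_d]$ contains a member of $H_d$. It can be found in time
  $2^{\mathcal{O}(L_d)}$.
\end{lemma}
\begin{proof}
  A uniformly random subset of size $s_d$ lies in a given set of density at least $1/q + \gamma$ with probability at
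  least
  \begin{equation*}
    (1/q + \gamma - s_d/L_d)^{s_d} \geq (1+\gamma)^{s_d} q^{-s_d} \geq 2^{\gamma s_d} q^{-s_d} = 8^{md} q^{-s_d}.
  \end{equation*}
  Call the last quantity $p$. We can thus repeatedly choose a subset that is contained in a proportion at least $p$ of
  the dense sets not yet served. After $\lceil L_d/p \rceil \leq 2L_d/p$ steps, at most $2^{L_d} e^{-L_d} < 1$ dense
  sets remain.
\end{proof}

Let $v$ be a node of depth $d < D$. Cut $J_v$ into $T = \lfloor |J_v|/L_d \rfloor$ consecutive \emph{cells} of length
$L_d$, discarding the remainder. Since $L_d = \mathcal{O}(\log n)$ and $|J_v| = \Omega(n^{3/4})$, we have
\begin{equation}\label{eq:cells}
  N_D^{1/3} \leq T \leq |J_v| \leq N_D.
\end{equation}
For $z \in A^{s_d}$, let $\Lambda_z$ be the set of triples $(a,k,e)$ in $[N_d] \times [Q] \times H_d$ such that the cell
named by the pool entry $(a,k)$ carries the word $z$ on the positions $e$. These sets partition the triples. Hence the
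first $z$ that minimizes $|\Lambda_z|$ satisfies $|\Lambda_z| \leq 2QL_d 8^{-md} N_d$. The pair $(z, \Lambda_z)$ can be
written with $\mathcal{O}(d^2 8^{-md} N_d)$ bits, so for $d \geq d_0$ the possible pairs have an injective encoding by
binary words of length $4^{-md}N_d$. The \emph{primary seed} of $v$ is the encoding of $(z, \Lambda_z)$. The samples
obtained by using primary seeds at all nodes are called \emph{primary samples}, and they are denoted by $P_v$.

\begin{lemma}\label{lem:primary}
  Let $\tau = \theta - 4\gamma$. For every $B$-source, every node $v$ of depth $d$, and every $G \subseteq \Omega$, we
  have
  \begin{equation}\label{eq:primary}
    \lambda_{P_v}(G) \geq (\pi_\tau(v) - \eta_d)\lambda(G) - \Delta_d
  \end{equation}
  except with probability at most $\delta_d$.
\end{lemma}
\begin{proof}
  We use downward induction on $d$. There is nothing to prove if $d = D$ or $\pi_\tau(v) \leq \eta_d$. So let $d < D$
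  and $\pi_\tau(v) > \eta_d$. Then $v$ is $\tau$-safe, that is, the good players have density at least $1/q + 3\gamma$
  in $J_v$.

  Call a cell \emph{good} if the good players have density at least $1/q + \gamma$ in it. If a proportion $g$ of the
  cells is good, then $1/q + 3\gamma \leq g + (1/q + \gamma) + 1/T$, so $g \geq \gamma$. The set $G_v$ of addresses
  naming good cells therefore has $\lambda(G_v) \geq \gamma/2$. Notice that $G_v$ depends only on $B$ and $v$.

  Apply the induction hypothesis to all children of $v$ and to both $G$ and $G_v$. Except with probability
  $2K\delta_{d+1}$, the history before $J_v$ is such that the pool $S$ of $v$ satisfies
  \begin{align*}
    \lambda_S(G)   &\geq (\pi_\tau(v) - \eta_{d+1})\lambda(G) - \Delta_{d+1} \quad \text{and} \\
    \lambda_S(G_v) &\geq (\eta_d - \eta_{d+1})\gamma/2 - \Delta_{d+1} \geq 2^{-d}.
  \end{align*}
  Fix such a history. By Lemma~\ref{lem:names} and \eqref{eq:cells}, a single cell is named by a proportion at most
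  $4N_d^{-1/3}$ of the pool. Thus the pool names at least $2^{-d-2}N_d^{1/3}$ distinct good cells. For each of them,
  choose one pool entry $(a,k)$ naming it and, by Lemma~\ref{lem:turan}, one set $e \in H_d$ occupied by good players.
  The words written on these sets are independent and uniform in $A^{s_d}$.

  Consider a possible value $(z, \Lambda)$ of the seed. If the seed takes this value, then each chosen set carries $z$
  exactly when its triple $(a,k,e)$ belongs to $\Lambda$. As $q^{-s_d} \leq 1/2$, this has probability at most
  \begin{equation*}
    (1 - q^{-s_d})^{2^{-d-2}N_d^{1/3}} \leq \exp\left(-2^{-d-2}N_d^{1/3 - 1/8}\right) \leq \exp(-N_d^{1/8}).
  \end{equation*}
  So the seed is spread. Lemma~\ref{lem:step} and \eqref{eq:errors} now give \eqref{eq:primary} with the required
  probability.
\end{proof}

\begin{corollary}\label{cor:anchor}
  Suppose that $b_i \leq \theta - 5\gamma$ and $d_0 \leq d \leq D$. There is a node $v$ of depth $d$ in $I_i$, depending
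  only on $B$, such that $\Pr[\lambda_{P_v}(G) < \gamma^2/8] \leq \delta_d$ for every $B$-source and every
  $G \subseteq \Omega$ with $\lambda(G) \geq \gamma/2$.
\end{corollary}
\begin{proof}
  With $\tau = \theta - 4\gamma$, we have $1 - b_i/\tau \geq \gamma$. By Lemma~\ref{lem:sun}, some node $v$ of depth $d$
  in $I_i$ has $\pi_\tau(v) \geq \gamma/2$. For this node, the right side of \eqref{eq:primary} is at least $\gamma^2/8$
  because $d \geq d_0$.
\end{proof}

\section{Samples from Later Blocks}
The bound obtained from Lemmas~\ref{lem:sun} and \ref{lem:primary} loses about $b_i/\theta$ in the block $I_i$, and this
is too much for a sharp threshold. In this section, we reduce the loss to about $b_i$ in all blocks that follow a sparse
block. The protocol knows neither the sparse block nor the nodes of Corollary~\ref{cor:anchor}, but there is room in a
seed to try them all.

Let $w$ be a node of depth $d$ with $2d_0 \leq d < D$. For every node $v$ of depth $\lfloor d/2 \rfloor$ in a block
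preceding that of $w$, and for every entry of $P_v$, record the letter of the player of $J_w$ named by this entry. This
gives a list of at most $hK^{d/2}N_d^{1/2} \leq hN_d^{9/16}$ letters. Since $4^{-md}N_d \geq N_d^{3/4}$, such lists have
an injective encoding by binary words of length $4^{-md}N_d$. The encoded list is the \emph{secondary seed} of $w$.
Running the recursion of Section~\ref{sec:samples} a second time, with secondary seeds, we obtain \emph{secondary
samples} $P'_w$ for all nodes $w$ of depth at least $2d_0$.

Let $\Phi_i$ be the concatenation of the primary samples of the nodes of depth $d_0$ in $I_i$. For
$2d_0 \leq d \leq D$, let $\Pi_{i,d}$ be the concatenation of the secondary samples of the nodes of depth $d$ in $I_i$.
These lists are determined when $I_i$ ends. A block has $K^d - K + 1$ nodes of depth $d$, so the lengths of the lists do
not depend on $n$. They are computable in time polynomial in $n$, because there are $\mathcal{O}(n^{1/4})$ nodes,
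$N_D = \mathcal{O}(n^2)$, and $L_D = \mathcal{O}(\log n)$. The following proposition contains everything else that we
need to know about them.

\begin{proposition}\label{prp:lists}
  Let $x$ be a $B$-source, and suppose that $b_{i_*} \leq \theta - 5\gamma$. Let $G_* \subseteq \Omega$ satisfy
  $\lambda(G_*) \geq \gamma/2$. There is an event $\mathcal{E}$ of probability at least $1/2$, determined when $I_{i_*}$
  ends, with the following properties.
  \begin{enumerate}[(i)]
    \item If $\mathcal{E}$ holds, then some entry of $\Phi_{i_*}$ lies in $G_*$.
    \item Let $i > i_*$, $2d_0 \leq d \leq D$, and $G \subseteq \Omega$. Conditionally on any history that ends just
          before $I_i$ and satisfies $\mathcal{E}$, we have
          \begin{equation*}
            \lambda_{\Pi_{i,d}}(G) \geq \lambda(G) - b_i - 4\gamma
          \end{equation*}
          except with probability at most $K^d \delta_d$.
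  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $v_d$ be the node of depth $d$ in $I_{i_*}$ given by Corollary~\ref{cor:anchor}, and let $\tau = 1 - 2\gamma$. For
  a node $w$, let $G'_w$ be the set of addresses naming good players of $J_w$. If $w$ is $\tau$-safe, then
  $\lambda(G'_w) \geq \gamma/2$. Let $\mathcal{E}$ be the event that $P_{v_{d_0}}$ has an entry in $G_*$ and that
  \begin{equation}\label{eq:anchor}
    \lambda_{P_{v_{\lfloor d/2 \rfloor}}}(G'_w) \geq \gamma^2/8
  \end{equation}
  for all $d$ with $2d_0 \leq d < D$ and all $\tau$-safe nodes $w$ of depth $d$ in the blocks after $I_{i_*}$. The sets
  $G'_w$ are not random, so $\mathcal{E}$ is determined when $I_{i_*}$ ends. It fails with probability at most
  $\delta_{d_0} + \sum_{d \geq 2d_0} hK^d \delta_{\lfloor d/2 \rfloor}$, which is at most $1/2$ for large $d_0$.
  Property (i) is immediate.

  Condition on a history as in (ii). Let $w$ be a $\tau$-safe node of depth $d$ in $I_i$ with $2d_0 \leq d < D$. Both
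  $|J_w|$ and $N_{\lfloor d/2 \rfloor}$ are at least $N_d^{1/3}$. By \eqref{eq:anchor} and Lemma~\ref{lem:names}, the
  secondary seed of $w$ records the letters of at least $\gamma^2 N_d^{1/3}/32$ distinct good players of $J_w$, and
  these players are fixed by the history. Hence the seed is spread, whatever is written in $I_i$ before $J_w$.

  We claim that every node $w$ of depth $d \geq 2d_0$ in $I_i$ satisfies
  \begin{equation}\label{eq:secondary}
    \lambda_{P'_w}(G) \geq \pi_\tau(w)\lambda(G) - \Delta_d
  \end{equation}
  except with probability $\delta_d$. This is trivial if $d = D$ or if $w$ is not $\tau$-safe. Otherwise, by downward
  induction, the pool $S$ of $w$ satisfies $\lambda_S(G) \geq \pi_\tau(w)\lambda(G) - \Delta_{d+1}$ except with
  probability $K\delta_{d+1}$. The claim now follows from Lemma~\ref{lem:step} and \eqref{eq:errors}.

  Let $\bar\pi$ be the average of $\pi_\tau$ over the nodes of depth $d$ in $I_i$. Since $b_i/\tau \leq b_i + 3\gamma$,
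  Lemma~\ref{lem:sun} gives $\bar\pi \geq 1 - b_i - 7\gamma/2$. Except with probability $K^d\delta_d$, all these nodes
  satisfy \eqref{eq:secondary}. As $\Delta_d \leq \gamma/2$, we then have
  \begin{equation*}
    \lambda_{\Pi_{i,d}}(G) \geq \bar\pi\lambda(G) - \Delta_d \geq \lambda(G) - (1 - \bar\pi) - \Delta_d
    \geq \lambda(G) - b_i - 4\gamma. \qedhere
  \end{equation*}
\end{proof}

Part (i) already shows that the constant $\theta$ of Lemma~\ref{lem:force} cannot be lowered for events of constant
probability. This contrasts with a coalition that may speak last, where for $q = 2$ a sublinear number of players can
make any such event almost certain \cite{KKL}.

\begin{theorem}\label{thm:one_sided}
  For every $\beta < 1 - 1/q$, there are $\rho > 0$ and, for all large $n$, sets $X_n$ of density at least $\rho$ in
  $A^n$ such that $\Pr[x \in X_n] \leq 3/4$ for every $B$-source $x$ with $|B| \leq \beta n$. No such sets exist for
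  $\beta > 1 - 1/q$.
\end{theorem}
\begin{proof}
  The second assertion follows from Lemma~\ref{lem:force}. For the first, choose $\gamma$ with
  $7\gamma < \theta - \beta$. Let $X_n$ consist of the words in which, for all $i < j$, every player of $I_j$ named by an
  entry of $\Phi_i$ writes $0$. In each block, at most $r = \sum_i |\Phi_i|$ players are constrained, and they are
  determined before the block begins. So $X_n$ has density at least $q^{-hr}$.

  The average of the densities $b_i$ is at most $\beta + \gamma < (1-\gamma)(\theta - 5\gamma)$. Hence $B$ has density
  at most $\theta - 5\gamma$ in two blocks $I_{i_*}$ and $I_j$ with $i_* < j$. Apply Proposition~\ref{prp:lists} to the
  set $G_*$ of addresses naming good players of $I_j$. With probability at least $1/2$, some good player of $I_j$ is
  constrained, and she then writes a nonzero letter with probability at least $1/2$.
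\end{proof}

\section{Resilient Dice and Elections}
In this section, we construct the protocols. Fix $\beta < \beta_q$ and $r \geq 2$, and choose $\gamma$ so small that
\begin{equation}\label{eq:gamma}
  \beta/\beta_q + 25\gamma < 1.
\end{equation}
Put $M = \gamma^{-3}$ and $t = r(2\gamma^{-3} + 1)$. We select depths $d_1, \ldots, d_h$ recursively and write
$\Pi_i = \Pi_{i,d_i}$. Given $d_i$ for $1 \leq i < j$, let $F_j = tM\sum_{i<j} |\Pi_i|$, and choose $d_j \geq 2d_0$ so
large that
\begin{equation}\label{eq:depths}
  htK^{d_j}\delta_{d_j} \leq q^{-F_j}/2.
\end{equation}
None of these numbers depends on $n$. The purpose of \eqref{eq:depths} is to keep the sampling in $I_j$ reliable even
in the rare event that the good voters of $I_j$ all vote the same way.

\subsection{Seats and Quorums}
A \emph{seat} is a tuple $(i,j,a,k)$ with $1 \leq i < j \leq h$, $a \in [|\Pi_i|]$, and $k \in [M]$. Below, the $a$th
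entry of $\Pi_i$ will appoint $M$ players of $I_j$ to the seats $(i,j,a,k)$. The next definition describes what the set
of seats with good occupants may look like.

\begin{definition}\label{def:quorum}
  A set $S$ of seats is a \emph{quorum} if there exist $b_1, \ldots, b_h \in [0,1]$ and $i_* \in \{1, \ldots, h\}$ such
  that
  \begin{enumerate}[(i)]
    \item $\sum_i b_i \leq (\beta + \gamma)h$, and $b_i \geq \theta - 5\gamma$ for all $i < i_*$;
    \item whenever $i_* < i < j \leq h$, there are at least $(1 - b_i - 5\gamma)|\Pi_i|$ values $a$ for which
          $(i,j,a,k) \in S$ for at least $(1 - b_j - 5\gamma)M$ values $k$.
  \end{enumerate}
\end{definition}

A superset of a quorum is a quorum. The family of quorums is a finite object that does not depend on $n$, so a protocol
can keep it in a table. The following lemma is where the value $\beta_q$ enters.

\begin{lemma}\label{lem:quorum}
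  Any two quorums intersect.
\end{lemma}
\begin{proof}
  Let $S$ and $S'$ be quorums with data $(b_i), i_*$ and $(b'_i), i'_*$, where $i_* \geq i'_*$. Call an index $i > i_*$
  \emph{light} if $b_i + b'_i < 1 - 10\gamma$. Suppose that there are two light indices $i < j$. As $i$ is light, some
  $a$ is among the values provided by (ii) for both $S$ and $S'$. As $j$ is light, there is then $k$ such that
  $(i,j,a,k) \in S \cap S'$.

  Assume now that at most one index is light, and put $\kappa = (i_* - 1)/h$. Using $1/h = \gamma$ and condition (i), we
  get
  \begin{equation*}
    (1 - \kappa - 2\gamma)(1 - 10\gamma) \leq \frac{1}{h}\sum_{i > i_*} (b_i + b'_i)
    \leq 2(\beta + \gamma) - (\theta - 5\gamma)\kappa,
  \end{equation*}
  whence $1 \leq 2\beta + (1-\theta)\kappa + 19\gamma$. Condition (i) also gives
  $(\theta - 5\gamma)\kappa \leq \beta + \gamma$, so $\kappa \leq (\beta + 6\gamma)/\theta$. Since
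  $1 - \theta \leq \theta$, we conclude that
  \begin{equation*}
    1 \leq 2\beta + \frac{1-\theta}{\theta}\beta + 25\gamma = \frac{\beta}{\beta_q} + 25\gamma.
  \end{equation*}
  This contradicts \eqref{eq:gamma}.
\end{proof}

\subsection{The Protocol}
A single vote would suffice for a coin. For more faces, we give each face several codewords, at least one of which will
suit the coalition at hand. This device comes from the codes for localized errors of Bassalygo, Gelfand, and Pinsker
\cite{BGP}.

The elements of $[t]$ are called \emph{labels}, and the label $c$ belongs to the face $c \bmod r$. For a player $y$, let
$g_c(y) \in \{0,1\}$ be the coefficient of $2^c$ in the binary expansion of $y$. For an unordered pair of distinct
labels $c$ and $c'$, define the \emph{districts}
\begin{equation*}
  U_j^{cc'} = \{y \in I_j : g_c(y) \neq g_{c'}(y)\}, \qquad 1 \leq j \leq h.
\end{equation*}
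For large $n$, the number $2^t$ divides $\ell$, so each district has $\ell/2$ elements.

\begin{lemma}\label{lem:label}
  For every coalition $B$, each face has a label $c$ such that the density of $B$ in $U_j^{cc'}$ is at most
  $b_j + \gamma$ for all $j$ and all $c' \neq c$.
\end{lemma}
\begin{proof}
  The functions $\chi_{cc'} = (-1)^{g_c + g_{c'}}$, indexed by the unordered pairs, are orthonormal for the uniform
  probability measure on $I_j$. The density of $B$ in $U_j^{cc'}$ equals
  $b_j - \langle \mathbf{1}_B, \chi_{cc'} \rangle$. By Bessel's inequality, it exceeds $b_j + \gamma$ for at most
  $\gamma^{-2}$ pairs. Over all blocks, such pairs involve at most $2h\gamma^{-2} = 2\gamma^{-3}$ labels, and each face
  has more labels than this.
\end{proof}

Voters are appointed in groups by the two-point sampling of Chor and Goldreich \cite{ChorG}. Let $p$ be the largest
prime not exceeding $\ell/2$. By the prime number theorem, $p \geq (1-\gamma)\ell/2 \geq M$ for large $n$. If
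$y_0, \ldots, y_{p-1}$ are the first $p$ players of a district, then its \emph{panels} are the tuples
$(y_{u + kw})_{k \in [M]}$, with subscripts taken modulo $p$. They are indexed by the pairs $(u,w) \in [p]^2$ in
lexicographic order. As $p^2 \leq N_D$, each address names a panel. The members of a uniformly random panel are pairwise
independent and uniform in $\{y_0, \ldots, y_{p-1}\}$.

For each pair of distinct labels $c$ and $c'$, we hold a \emph{contest}. In it, the seat $(i,j,a,k)$ is occupied by the
$k$th member of the panel of $U_j^{cc'}$ named by the $a$th entry of $\Pi_i$. A player may occupy many seats. An
occupant $y$ votes for $c$ if $x_y = g_c(y)$, votes for $c'$ if $x_y = g_{c'}(y)$, and abstains otherwise. We say that
$c$ \emph{beats} $c'$ if the seats whose occupants vote for $c$ form a quorum. No occupant votes for both labels, so by
Lemma~\ref{lem:quorum} two labels cannot beat each other.

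If some label beats all others, then it is unique, and we let $f_n(x)$ be its face. Otherwise we let $f_n(x) = 0$. The
map $f_n$ is computable in time polynomial in $n$.

\begin{proposition}\label{prp:protocol}
  Let $\beta < \beta_q$. For every $r \geq 2$, the die $(f_n)$ is $\beta$-resilient. Moreover, there is a
  $\beta$-resilient election computable in polynomial time.
\end{proposition}
\begin{proof}
  Let $|B| \leq \beta n$, and let $x$ be a $B$-source. For large $n$, we have $\sum_i b_i \leq (\beta + \gamma)h$. Since
  $1/3 \leq \beta_q < \theta$, it follows from \eqref{eq:gamma} that $\beta + \gamma < \theta - 5\gamma$. So there is a
  least index $i_*$ with $b_{i_*} \leq \theta - 5\gamma$, and condition (i) of Definition~\ref{def:quorum} holds. Let
  $G_*$ be the set of addresses naming good players of $[n]$. Then $\lambda(G_*) \geq 1/4$. Let $\mathcal{E}$ be the
  event given by Proposition~\ref{prp:lists}, and put
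  \begin{equation*}
    \rho = \prod_{j=1}^h \frac{q^{-F_j}}{2}.
  \end{equation*}
  We claim that, conditionally on any history that ends with $I_{i_*}$ and satisfies $\mathcal{E}$, each face has
  probability at least $\rho$.

  Fix a face, and let $c$ be its label from Lemma~\ref{lem:label}. For $c' \neq c$, the good players have density at
  least $1 - b_j - 2\gamma$ among the first $p$ players of $U_j^{cc'}$. By Chebyshev's inequality, all but a proportion
  $1/(4M\gamma^2) = \gamma/4$ of the panels of this district have at least $(1 - b_j - 3\gamma)M$ good members, counted
  with multiplicity. Let $G_j^{c'}$ be the set of addresses naming these panels. Lemma~\ref{lem:names}, applied to the
  other panels, shows that $\lambda(G_j^{c'}) \geq 1 - \gamma$.

  For $i > i_*$, let $\mathcal{F}_i$ be the event that both of the following hold.
  \begin{enumerate}[(a)]
    \item Every good player $y$ of $I_i$ who occupies a seat in a contest involving $c$ writes $g_c(y)$.
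    \item We have $\lambda_{\Pi_i}(G_j^{c'}) \geq 1 - b_i - 5\gamma$ for all $j > i$ and all $c' \neq c$.
  \end{enumerate}
  This event is determined when $I_i$ ends. Condition on any history that ends just before $I_i$ and satisfies
  $\mathcal{E}$. The history fixes the occupants in $I_i$, and at most $F_i$ players are concerned by (a). So (a) has
  probability at least $q^{-F_i}$. By Proposition~\ref{prp:lists} and \eqref{eq:depths}, condition (b) fails with
  probability at most $q^{-F_i}/2$. Thus $\mathcal{F}_i$ has conditional probability at least $q^{-F_i}/2$. Multiplying
  over the blocks, we see that, given a history as in the claim, all the events $\mathcal{F}_i$ with $i > i_*$ hold with
  probability at least $\rho$.

  Suppose that they hold, and consider the contest between $c$ and any other label. By (b), the seats $(i,j,a,k)$ with
  $i > i_*$ and a good occupant form a quorum. By (a), their occupants vote for $c$. Hence $c$ beats all other labels,
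  and the claim is proved. As $\Pr[\mathcal{E}] \geq 1/2$, each face has probability at least $\rho/2$.

  For the election, let $\Phi$ be the concatenation of $\Phi_1, \ldots, \Phi_h$. Its length depends only on $q$ and
  $\gamma$, so we may use the above die with $r = |\Phi|$. If the die shows $\mu$, the leader is the player of $[n]$
  named by the $\mu$th entry of $\Phi$. A history that ends with $I_{i_*}$ and satisfies $\mathcal{E}$ determines an
  entry of $\Phi_{i_*}$ that names a good player. By the claim, the die selects this entry with conditional probability
  at least $\rho$. So the leader is good with probability at least $\rho/2$.
\end{proof}

Propositions~\ref{prp:attack} and \ref{prp:protocol} combine to our main theorem.

\begin{theorem}\label{thm:main}
  Let $q \geq 2$ and $r \geq 2$, and let the players write letters of an alphabet of size $q$. If
  $\beta < (q-1)/(2q-1)$, then there exist a $\beta$-resilient die with $r$ faces and a $\beta$-resilient election, both
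  computable in polynomial time. If $\beta > (q-1)/(2q-1)$, then no die and no election is $\beta$-resilient. In
  particular, the threshold for one-bit messages is $1/3$.
\end{theorem}

Since $1/2 - \beta_q = 1/(4q-2)$, we also learn how long the messages must be in order to approach the resilience of
unrestricted protocols.

\begin{corollary}
  Let $0 < \varepsilon < 1/2$, and suppose that each message consists of $s$ bits. Then
  $(1/2 - \varepsilon)$-resilient coins and elections exist if $2^{s+2} - 2 > 1/\varepsilon$, and they do not exist if
  $2^{s+2} - 2 < 1/\varepsilon$.
\end{corollary}

\section{Open problems}
Theorem~\ref{thm:main} leaves the critical value itself undecided. Taking $\varepsilon$ of order $n^{-1/2}$ in the proof
of Proposition~\ref{prp:attack}(i) shows that $\beta_q n + \mathcal{O}(\sqrt{n})$ players can push the probability of
some face below any given positive constant.

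\begin{question}
  Is there a $1/3$-resilient coin with one-bit messages?
\end{question}

The constant $\rho$ in the proof of Proposition~\ref{prp:protocol} decreases extremely fast as $\beta$ approaches
$\beta_q$, since we wait for all good voters to agree by chance.

\begin{problem}
  Determine the order of the best possible success probability as a function of $\beta_q - \beta$.
\end{problem}

Finally, Lemma~\ref{lem:force} counts words, and its application depends on the good players using the uniform
distribution.

\begin{question}
  What is the threshold if the protocol may prescribe for each player a nonuniform distribution on $A$, possibly
  depending on the history?
\end{question}

\end{document}
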